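\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,cite,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NSW}{NSW}
\DeclareMathOperator{\OPT}{OPT}

\title{Approximating Nash Social Welfare\\ by an Ascending Auction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic $(2+\eps)$-approximation algorithm for the Nash social welfare (NSW) problem with submodular valuations and arbitrary weights. The algorithm is an ascending auction in which an agent who falls short of a target value either bids on one more item or lowers the target. Two invariants lead to a single inequality, from which we read off both the approximation factor and the running time. This gives a short proof of a stronger form of the theorem of Garg, Husi\'c, Li, V\'egh, and Vondr\'ak, who obtained the factor $4+\eps$ for equal weights and a weight-dependent factor in general.
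\end{abstract}

\section{Introduction}
Let $A$ be a set of $n$ agents and $M$ a set of $m$ indivisible items. Agent $i$ has a valuation $v_i:2^M\to\RR_{\ge0}$ and a weight $w_i>0$, and the weights add up to $1$. An \emph{allocation} is a family $\cS=(S_i)_{i\in A}$ of disjoint subsets of $M$. Its \emph{Nash social welfare} is
\[
\NSW(\cS)=\prod_{i\in A}v_i(S_i)^{w_i}.
\]
We write $\OPT$ for the maximum of this quantity, and call $\cS$ an \emph{$\alpha$-approximation} if $\NSW(\cS)\ge\OPT/\alpha$. An instance is \emph{symmetric} if all weights equal $1/n$; the general problem is called \emph{asymmetric}. The objective is a standard compromise between efficiency and fairness. Multiplying a valuation by a positive constant has no effect on approximation factors.

\paragraph{Submodular valuation functions}
A \emph{valuation} is a monotone set function $v$ with $v(\emptyset)=0$. It is \emph{submodular} if the marginal value $v(j\mid S)\coloneqq v(S\cup\{j\})-v(S)$ of each item $j$ is non-increasing in $S$. Adding the items of $S\setminus R$ to $R$ one at a time then shows that
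\begin{equation}\label{eq:submod}
v(S)\le v(R)+\sum_{j\in S\setminus R}v(j\mid R)\qquad\forall R,S\subseteq M.
\end{equation}
We access valuations through value oracles. As in \cite{GHLVV}, the algorithm works with logarithms and real powers, and evaluating these counts as an arithmetic operation.

\paragraph{Our contributions}
The main theorem of Garg, Husi\'c, Li, V\'egh, and Vondr\'ak \cite[Theorem~1.1]{GHLVV} gives a deterministic algorithm for submodular valuations that uses $\mathrm{poly}(n,m,1/\eps)$ arithmetic operations and oracle calls. Its factor is $4+\eps$ for symmetric instances and $(n\max_i w_i+2+\eps)\ee$ for asymmetric ones. We prove the following statement, which implies both bounds.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$, the asymmetric NSW problem with submodular valuations has a deterministic $(2+\eps)$-approximation algorithm that uses $\mathrm{poly}(n,m,1/\eps)$ arithmetic operations and value oracle calls.
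\end{theorem}

The proof needs no rematching argument and treats all weights at once. Its only outside ingredient is duality for maximum-weight bipartite matching. To our knowledge, the best factor known before was $3.56+\eps$, by a randomized algorithm \cite{BFHLZ}, even for symmetric instances.

The second result of \cite{GHLVV} turns any allocation of a symmetric instance into a $\frac12$-EFX allocation (a relaxed form of envy-freeness) while keeping at least half of the NSW value. We neither use nor reprove that result. Applied to our output, it lowers their factor for $\frac12$-EFX allocations from $8+\eps$ to $4+\eps$.

\subsection{Related work}
\paragraph{Additive valuations}
Cole and Gkatzelis \cite{CG} found the first constant-factor approximation for symmetric NSW, using spending-restricted market equilibria. Barman, Krishnamurthy, and Vaish \cite{BKV} reached $\ee^{1/\ee}+\eps$ with a price-raising algorithm. Feng and Li \cite{FL} obtained the same factor for arbitrary weights from a configuration LP, and Feng, Hu, and Li \cite{FHL} replaced this LP by a compact convex program. For a recent improvement on the factor $\ee^{1/\ee}$, see Viswanathan \cite{Vis}.

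\paragraph{Submodular valuations}
Garg, Kulkarni, and Kulkarni \cite{GKK} showed that beating $\ee/(\ee-1)$ is NP-hard. They also introduced the scheme of setting aside a matching, distributing the other items, and rematching. For symmetric instances, this scheme gave constant factors for Rado valuations \cite{GHV} and then for all submodular valuations \cite{LV}. The local search of \cite{GHLVV} simplified the middle step and brought the factor down to $4+\eps$. Chekuri, Kulkarni, Mehta, and Vondr\'ak \cite{CKMV} later gave a simple randomized $5$-approximation within the same scheme.

For arbitrary weights, the first constant factor was $233+\eps$, by Feng, Hu, Li, and Zhang \cite{FHLZ}. Bei, Feng, Hu, Li, and Zhang \cite{BFHLZ} reduced it to $3.56+\eps$. Both works round the configuration LP. The latter has running time exponential in $\mathrm{poly}(1/\eps)$ and a partly computer-assisted analysis.

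\paragraph{Ascending auctions}
Our bidding rule descends from the auction of Kelso and Crawford \cite{KC}. Fu, Kleinberg, and Lavi \cite{FKL} showed that for submodular bidders, an ascending auction reaches a \emph{conditional equilibrium}, and that such an outcome has at least half the optimal utilitarian welfare. Auctions for divisible goods have been applied to NSW in \cite{GHVauction}. Section~\ref{sec:comparison} explains what we take from earlier work.

\paragraph{Notation}
Logarithms are natural, $\log0=-\infty$, and $x^+=\max\{x,0\}$. We abbreviate $S\cup\{j\}$ to $S+j$, $v(\{j\})$ to $v(j)$, and $\sum_{j\in S}p_j$ to $p(S)$. We put
\[
u_i(S)\coloneqq w_i\log v_i(S),\qquad\text{so that}\qquad \log\NSW(\cS)=\sum_{i\in A}u_i(S_i).
\]

\paragraph{Overview of the paper}
Section~\ref{sec:alg} contains the algorithm, the proof of Theorem~\ref{thm:main}, and a comparison with earlier proofs. Section~\ref{sec:conclusion} lists two open questions.

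\section{An auction algorithm for Nash social welfare}\label{sec:alg}
Algorithm~\ref{alg:auction} has two phases and uses the parameters
\[
L\coloneqq\log(4m),\qquad \delta\coloneqq\frac{\log(1+\eps/2)}{n+m}.
\]

\begin{algorithm}[htbp]
\DontPrintSemicolon
\KwIn{Submodular valuations $(v_i)_{i\in A}$, weights $(w_i)_{i\in A}$, and $\eps\in(0,1]$.}
\KwOut{Allocation $\cR=(R_i)_{i\in A}$.}
Compute $q$ and rescale the valuations as in Lemma~\ref{lem:start}; if $\OPT=0$, return any allocation\;
$R_i\gets\emptyset$ and $t_i\gets L$ for all $i\in A$;\quad $p_j\gets(q_j-L)^+$ for all $j\in M$\;
\While{some agent $i$ has $u_i(R_i)<t_i$}{
  \eIf{some item $j\notin R_i$ has $f_i(j\mid R_i)\ge p_j+\delta$, with $f_i$ as in \eqref{eq:f},}{
    take $j$ from its owner, if any; $R_i\gets R_i+j$; $p_j\gets p_j+\delta$\tcp*{bid}
  }{
    $t_i\gets t_i-\delta$\tcp*{lower the target}
  }
}
\Return{$\cR$}\;
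\caption{Ascending auction for the submodular NSW problem}\label{alg:auction}
\end{algorithm}

\paragraph{Phase 1: Starting prices}
One matching computation gives rough prices $q\in\RR^M_{\ge0}$ and a scaling of the valuations. This phase is there to make the length of the auction independent of the numbers in the input.

\paragraph{Phase 2: Auction}
Each item has a price $p_j\ge0$. Each agent has a bundle $R_i$ and a \emph{target} $t_i\in\RR$, and is \emph{active} if $u_i(R_i)<t_i$. Agent $i$ bids according to the function
\begin{equation}\label{eq:f}
f_i(S)\coloneqq w_i\,g\big(v_i(S)\,\ee^{-t_i/w_i}\big),\qquad\text{where}\qquad
g(x)\coloneqq\begin{cases}x/2&\text{if }0\le x\le2,\\ 1+\log(x/2)&\text{if }x\ge2.\end{cases}
\end{equation}
Here $t_i$ is the current target, so $f_i$ changes whenever $t_i$ does. One should think of $f_i$ as a submodular substitute for $(u_i-t_i)^+$.

Prices only go up and targets only go down. We write $U\coloneqq M\setminus\bigcup_iR_i$ for the set of \emph{unsold} items. An item that has received a bid always has an owner afterwards, so unsold items still have their starting prices. If a complete allocation is required, they can be handed out arbitrarily at the end.

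\medskip
Section~\ref{sec:start} carries out Phase 1. Section~\ref{sec:invariants} establishes two invariants of the auction, and Section~\ref{sec:bound} turns them into an upper bound on $\OPT$. Section~\ref{sec:finish} deduces Theorem~\ref{thm:main} from this bound.

\subsection{Starting prices from a matching}\label{sec:start}
We use the following standard form of matching duality; see \cite{Kuhn} and \cite[Chapter~17]{Schrijver}. Given a bipartite graph on $A\cup M$ with edge weights $c_{ij}$, the Hungarian method decides in strongly polynomial time whether some matching covers $A$. If so, it finds such a matching, together with $a\in\RR^A$ and $q\in\RR_{\ge0}^M$, such that $c_{ij}\le a_i+q_j$ on every edge and the matching has weight $a(A)+q(M)$.

\begin{lemma}\label{lem:start}
In strongly polynomial time, we can either conclude that $\OPT=0$, or find $q\in\RR^M_{\ge0}$ and rescale the valuations so that
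\begin{align}
u_i(S)&\le\max_{j\in S}q_j\qquad\forall i\in A,\ \emptyset\ne S\subseteq M,\label{eq:q-upper}\\
\log\OPT&\ge q(M)-\log m.\label{eq:q-lower}
\end{align}
\end{lemma}
\begin{proof}
Apply the Hungarian method to the edges $ij$ with $v_i(j)>0$, weighted by $c_{ij}=u_i(j)$. By \eqref{eq:submod} with $R=\emptyset$, we have $v_i(S)\le m\max_{j\in S}v_i(j)$ for nonempty $S$. Hence $\OPT=0$ if no matching covers $A$. Otherwise,
\[
u_i(S)\le w_i\log m+a_i+\max_{j\in S}q_j\qquad\text{and}\qquad\log\OPT\ge a(A)+q(M),
\]
the latter because the matching is itself an allocation. Now divide each $v_i$ by $m\,\ee^{a_i/w_i}$. This subtracts $w_i\log m+a_i$ from $u_i$, and $\log m+a(A)$ from $\log\OPT$.
\end{proof}
From now on, we assume $\OPT>0$, and hence $n\le m$, and we work with the rescaled valuations.

\subsection{Invariants of the auction}\label{sec:invariants}
We need three facts about the bidding functions.

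\begin{lemma}\label{lem:f}
For every agent $i$ and every value of $t_i$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{f:sub} $f_i$ is a submodular valuation.
\item\label{f:bounds} $u_i(S)-t_i+(1-\log2)w_i\le f_i(S)\le(u_i(S)-t_i)^++w_i/2$ for all $S\subseteq M$.
\item\label{f:step} Lowering $t_i$ by $\delta$ increases each value $f_i(S)$ by an amount in $[0,\delta]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $g(0)=0$ and $g'(x)=\min\{1/2,1/x\}$, so $g$ is increasing and concave. If $S\subseteq T$, then adding an item to $S$ moves the argument of $g$ at least as far as adding it to $T$, and from a starting point that is no larger. This proves \ref{f:sub}.

The function $g(x)-\log x$ is non-increasing. It equals $1/2$ at $x=1$ and $1-\log2$ for $x\ge2$. As $g(x)\le1/2$ for $x\le1$, we obtain
\[
\log x+1-\log2\le g(x)\le(\log x)^++1/2,
\]
which is \ref{f:bounds}. We also obtain $g(x)\le g(\lambda x)\le g(x)+\log\lambda$ for $\lambda\ge1$, and $\lambda=\ee^{\delta/w_i}$ gives \ref{f:step}.
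\end{proof}

The invariants say that agents never overpay for what they hold, and that no set is much cheaper than an agent's value for it.

\begin{lemma}[Invariants]\label{lem:invariants}
Initially and after every iteration, each agent $i$ satisfies
\begin{align}
p(T)&\le f_i(T)&&\forall T\subseteq R_i,\label{eq:inv-own}\\
f_i(S)&\le p(S)+w_i/2+\delta(|S|+1)&&\forall S\subseteq M.\label{eq:inv-all}
\end{align}
\end{lemma}
\begin{proof}
At the start, \eqref{eq:inv-own} is trivial. So is \eqref{eq:inv-all} for $S=\emptyset$. For other sets, Lemma~\ref{lem:f}\ref{f:bounds} and \eqref{eq:q-upper} give $f_i(S)-w_i/2\le\max_{j\in S}(q_j-L)^+\le p(S)$.

Suppose that agent $i$ bids on $j$. Raising a price preserves \eqref{eq:inv-all}. For \eqref{eq:inv-own}, we only need to check the sets $T+j$, where $T$ is a subset of the old bundle $R_i$. By submodularity, the new price of such a set is
\[
p(T)+p_j+\delta\le f_i(T)+f_i(j\mid R_i)\le f_i(T+j).
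\]

Suppose that agent $i$ lowers the target. Then $f_i$ does not decrease, which preserves \eqref{eq:inv-own}. Just before this step, the agent was active, so $f_i(R_i)\le w_i/2$ by Lemma~\ref{lem:f}\ref{f:bounds}. No bid was available, so $f_i(j\mid R_i)<p_j+\delta$ for all $j\notin R_i$. Thus \eqref{eq:submod} gave $f_i(S)\le w_i/2+p(S)+\delta|S|$ for every $S$. By Lemma~\ref{lem:f}\ref{f:step}, the step adds at most $\delta$ to $f_i(S)$.
\end{proof}

\subsection{Bounding the optimum}\label{sec:bound}
\begin{lemma}\label{lem:key}
Initially and after every iteration,
\[
\log\OPT\le\sum_{i\in A}\max\{u_i(R_i),t_i\}+p(U)+\log(2+\eps).
\]
\end{lemma}
\begin{proof}
Let $(S_i)_{i\in A}$ be an optimal allocation. Combine the lower bound of Lemma~\ref{lem:f}\ref{f:bounds} with \eqref{eq:inv-all}, and its upper bound with \eqref{eq:inv-own}. This gives, respectively,
\begin{align}
u_i(S_i)&\le t_i+p(S_i)+(\log2-\tfrac12)w_i+\delta(|S_i|+1),\label{eq:per-agent}\\
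t_i+p(R_i)&\le\max\{u_i(R_i),t_i\}+\tfrac12w_i.\notag
\end{align}
Add both inequalities over all agents. The claim follows from $\sum_ip(S_i)\le p(M)=p(U)+\sum_ip(R_i)$, from $\sum_iw_i=1$, and from $\log2+\delta(m+n)=\log(2+\eps)$.
\end{proof}

\subsection{Running time and approximation guarantee}\label{sec:finish}
It remains to show that the auction stops quickly and that $p(U)=0$ when it does. Both facts come from comparing Lemma~\ref{lem:key} with \eqref{eq:q-lower}. Since $\log m+\log(2+\eps)<L$, the comparison gives
\[
q(M)-L<\sum_{i\in A}\max\{u_i(R_i),t_i\}+p(U).
\]
Split $q(M)$ over the bundles and $U$, and note that $q_j-p_j=\min\{q_j,L\}$ for $j\in U$. We get that, throughout the auction,
\begin{equation}\label{eq:slack}
\sum_{i\in A}d_i+\sum_{j\in U}\min\{q_j,L\}<L,\qquad\text{where}\quad d_i\coloneqq q(R_i)-\max\{u_i(R_i),t_i\}.
\end{equation}
An active agent has $d_i\ge-t_i\ge-L$. Every other agent has $d_i\ge0$ by \eqref{eq:q-upper}.

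\begin{lemma}\label{lem:time}
The auction stops after $O(nm^2L/\eps)$ iterations.
\end{lemma}
\begin{proof}
If agent $i$ is active, then \eqref{eq:slack} gives $-t_i-(n-1)L<L$, that is, $t_i>-nL$. Targets start at $L$, so each is lowered $O(nL/\delta)$ times. Right after $i$ bids on $j$, we can use \eqref{eq:inv-own}, Lemma~\ref{lem:f}\ref{f:bounds}, and \eqref{eq:q-upper} to get
\[
p_j\le f_i(j)\le(q_j-t_i)^++\tfrac12\le q_j+nL+\tfrac12.
\]
The starting price of $j$ is at least $q_j-L$, so each item receives $O(nL/\delta)$ bids. Finally, $n\le m$ and $1/\delta=O(m/\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An iteration takes $O(m)$ operations and oracle calls, so Lemmas~\ref{lem:start} and~\ref{lem:time} give the running time. At termination no agent is active, and hence all $d_i$ are nonnegative. By \eqref{eq:slack}, every unsold item $j$ has $q_j<L$, and therefore $p_j=0$. Lemma~\ref{lem:key} now reads
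\[
\log\OPT\le\sum_{i\in A}u_i(R_i)+\log(2+\eps)=\log\big((2+\eps)\NSW(\cR)\big).\qedhere
\]
\end{proof}

\begin{remark}
The configuration LP maximizes $\sum_i\mathbb{E}[u_i(S_i)]$ over random sets $S_i$ with $\sum_i\Pr[j\in S_i]\le1$ for every item $j$. Inequality \eqref{eq:per-agent} holds for every set $S_i$. Taking expectations, Lemma~\ref{lem:key} remains true with the LP value in place of $\log\OPT$. Letting $\eps\to0$ shows that the integrality gap, measured on the NSW scale, is at most $2$. The bound in \cite{BFHLZ} is $3.45$.
\end{remark}

\subsection{Comparison with earlier proofs}\label{sec:comparison}
The proof in \cite{GHLVV} sets aside the items of a matching. It runs a local search on the other items, with each agent endowed with the value of a favorite item, and then rematches. An alternating-path lemma is needed to remove the endowments. The AM--GM inequality accounts for optimal bundles that contain several matched items, and this is where the factor comes to depend on the weights. The symmetric and asymmetric bounds use different prices and separate calculations.

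None of these steps is needed here. All items are sold in one auction, where valuable items are handled by the logarithmic part of $g$ and small ones by its linear part. The matching supplies only a starting point. If prices started at $0$ and targets at $u_i(M)$, the invariants would still hold, and Lemma~\ref{lem:key} alone would give the factor $2+\eps$ at termination.

Several ingredients are due to others. With the targets held fixed, Lemma~\ref{lem:invariants} is essentially the argument that an ascending auction reaches a conditional equilibrium \cite{FKL}. The idea of bringing such price arguments to NSW, through a concave transform of the valuations, comes from \cite{GHLVV}. The function $x\mapsto g(2x)$ appears in the convex program of \cite{FHL} for additive valuations. There it is applied to single items, relative to a water level, and is linked to the spending restrictions of \cite{CG}. What we add is to apply this function to whole bundles and to let each agent's level fall during the auction. We also add the use of \eqref{eq:slack} to control both the running time and the unsold items.

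\section{Conclusion}\label{sec:conclusion}
An ascending auction with falling targets approximates submodular NSW within $2+\eps$ for all weights. A gap remains between this factor and the hardness bound $\ee/(\ee-1)$ of \cite{GKK}, and it would be interesting to know whether the factor $2$ can be beaten. A second question is whether the increments $\delta$ can be avoided, giving a strongly polynomial $2$-approximation.

\end{document}
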